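\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\U}{\mathscr{U}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\dens}{\mathrm{dens}(\aleph_1)}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\s}{\subseteq}
\newcommand{\rest}{\mathbin{\upharpoonright}}

\title{Non-Galvin ultrafilters and Kunen's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in \textsf{ZFC} that if $2\leq n<\omega$ and some uniform ultrafilter over $\aleph_n$ is generated by $\lambda<\aleph_\omega$ sets, then $2^{\aleph_n}\leq\lambda$. The same holds for $n=1$, except possibly when $\lambda=\aleph_2$ and $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$. Up to this one configuration, this answers Kunen's problem at every $\aleph_n$, $n\geq 1$, in the negative for characters below $\aleph_\omega$. For larger characters the result holds modulo a covering number.
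\end{abstract}
\maketitle

\section{Introduction}
For a filter $\mathscr F$, let $\Gal(\mathscr F,\mu,\lambda)$ assert that among any $\lambda$ members of $\mathscr F$ one can find $\mu$ whose intersection lies in $\mathscr F$. Galvin proved $\Gal(\mathscr F,\kappa,\kappa^+)$ for normal filters over $\kappa=\kappa^{<\kappa}$ \cite{BHM}. Filters and ultrafilters violating this property were constructed by Abraham and Shelah \cite{AS} and, in many further settings, by Benhamou, Garti, Gitik and Poveda \cite{BGGP}.

Here we ask for a failure of Galvin's property shared by \emph{all} uniform ultrafilters over a small uncountable cardinal $\kappa$. The natural candidate is the failure of $\Gal(\U,2^\kappa,2^\kappa)$, considered by Kanamori \cite{Kan}. If $2^\kappa$ is regular, this instance of Galvin's property holds exactly when $\U$ is generated by fewer than $2^\kappa$ sets. Writing $\mathfrak u_\kappa$ for the least number of generators of a uniform ultrafilter over $\kappa$, we arrive at a longstanding problem of Kunen (see \cite[\S1]{BMS}): \emph{is $\mathfrak u_{\aleph_1}<2^{\aleph_1}$ consistent?} The same can be asked at every $\aleph_n$.

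The inequality $\mathfrak u_\kappa<2^\kappa$ is consistent for $\kappa=\aleph_0$ and for supercompact $\kappa$ (Carlson; see \cite{BFFM}). Raghavan and Shelah obtained it, from large cardinals, for $\kappa=\aleph_{\omega+1}$ and for a weakly inaccessible continuum \cite{RS}. The closest \textsf{ZFC} results we know of bound the dominating number at $\kappa$ in terms of the reaping number at $\kappa$ \cite{RS2,FS}. We show that at the $\aleph_n$'s an ultrafilter bounds the size of the whole power set. Let $\cov(\lambda,\nu)$ denote the cofinality of $([\lambda]^{\leq\nu},\s)$.

\begin{theorem}\label{main}
Let $1\leq n<\omega$ and let $\lambda\geq\max\{\mathfrak u_{\aleph_n},\aleph_3\}$ be such that $\cov(\lambda,\aleph_n)=\lambda$. Then $2^{\aleph_n}\leq\lambda$.
\end{theorem}

The covering assumption is automatic below $\aleph_\omega$, and we get:

\begin{corollary}\label{kunen}
Let $1\leq n<\omega$ and suppose that $\mathfrak u_{\aleph_n}<\aleph_\omega$.
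\begin{enumerate}
\item If $n\geq 2$ then $\mathfrak u_{\aleph_n}=2^{\aleph_n}$.
\item If $n=1$ then either $\mathfrak u_{\aleph_1}=2^{\aleph_1}$, or else $\mathfrak u_{\aleph_1}=\aleph_2$ and $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$.
\end{enumerate}
\end{corollary}

For example, the existence of an $\aleph_2$-generated uniform ultrafilter over $\omega_1$ implies $2^{\aleph_0}\leq\aleph_3$. If $0^\#$ does not exist we obtain $2^{\aleph_n}\leq(\mathfrak u_{\aleph_n})^+$ with no restriction on the size of $\mathfrak u_{\aleph_n}$. Our results fall short of a complete solution of Kunen's problem. We neither refute nor force the second alternative in (2), and we do not remove the covering assumption above $\aleph_\omega$.

\smallskip

The proof has three parts. In \S\ref{SecDense} we show that there is a family of at most $\mathfrak u_{\aleph_1}$ uncountable sets such that every uncountable subset of $\omega_1$ contains one of them. In \S\ref{SecContinuum}, which is the heart of the paper, we prove that such a family and a small reaping family on $\omega$ together bound the continuum. For this we arrange many reals in an array with $\aleph_1$ mutually independent columns and $\aleph_2$ rows. The reaping family imposes linear relations along the rows, and independence turns these relations into so much information that some row is determined by an initial segment. In \S\ref{SecHigher} we pass from $2^{\aleph_0}$ to $2^{\aleph_n}$ by counting branches of trees, and we also treat regular ultrafilters over arbitrary uncountable cardinals.

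\subsection{Notation}
We write $\chi(\U)$ for the least size of a base of $\U$. Recall that $\chi(\U)>\kappa$ if $\U$ is uniform over $\kappa$, and that $\chi$ does not increase under Rudin--Keisler projections. An ultrafilter is \emph{$(\nu,\kappa)$-regular} if there is a $\kappa$-sequence of its members such that each point lies in fewer than $\nu$ terms of the sequence. An ultrafilter over $\kappa$ is \emph{regular} if it is $(\omega,\kappa)$-regular.

As usual, $\mathfrak d$ is the cofinality of $\omega^\omega$ under pointwise domination. The reaping number $\mathfrak r$ is the least size of a family of infinite subsets of $\omega$ such that every function $\omega\to2$ is constant on a member of the family. We let $\dens$ be the least size of a family $\mathcal D\s[\omega_1]^{\aleph_1}$ such that every uncountable subset of $\omega_1$ contains a member of $\mathcal D$. We put $E^\kappa_\nu:=\{\alpha<\kappa\mid\cf(\alpha)=\nu\}$ and $\max\emptyset:=0$.

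Fix a large regular cardinal $\Theta$. A \emph{$\lambda$-model} is an $N\prec H(\Theta)$ with $|N|=\lambda$ and $\lambda+1\s N$. Every member of such an $N$ of size at most $\lambda$ is a subset of $N$.

\section{Dense families from small ultrafilters}\label{SecDense}

A base of an ultrafilter provides a subset of a given set \emph{or of its complement}. We show that over $\omega_1$ the alternative can be removed.

\begin{theorem}\label{dense}
$\dens\leq\mathfrak u_{\aleph_1}$.
\end{theorem}

\begin{proof}
Let $\U$ be a uniform ultrafilter over $\omega_1$, let $\lambda:=\chi(\U)$ and let $N$ be a $\lambda$-model with $\U\in N$. Then $\U\cap N$ is a base for $\U$. Fix in $N$ a sequence of injections $e_\alpha\colon\alpha+1\to\omega$, for $\alpha<\omega_1$.

\begin{claim}\label{bounded}
Every $f\colon\omega_1\to\omega$ is bounded on an uncountable set in $N$.
\end{claim}

\begin{proof}[Proof of claim]
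Suppose first that the ultrapower $\omega^{\omega_1}/\U$ has cofinality at most $\lambda$. Then there are $t\in\omega^{\omega_1}\cap N$ and $B\in\U\cap N$ with $f\leq t$ on $B$. For some $m$ the set $B\cap t^{-1}\{m\}$ is uncountable, and it is as required.

So assume that every family of at most $\lambda$ functions $\omega_1\to\omega$ is bounded modulo $\U$. If the family belongs to $N$, so does some bound. Let $t_0\in N$ bound the functions $\alpha\mapsto e_\alpha(\beta)$, for $\beta<\omega_1$, and put
$$F_\alpha:=\{\beta\leq\alpha\mid e_\alpha(\beta)\leq t_0(\alpha)\}.$$
Each $F_\alpha$ is finite, and each $\beta$ belongs to $F_\alpha$ for $\U$-many $\alpha$. Let $h\in N$ bound the constant functions and the functions $\alpha\mapsto\max e_\delta[F_\alpha\cap\delta]$, for $\delta<\omega_1$. Define
$$g_\delta(m):=\max\{f(\beta)\mid\beta<\delta,\ e_\delta(\beta)\leq m\}.$$
Then $\max f[F_\alpha\cap\delta]\leq g_\delta(h(\alpha))$ for $\U$-many $\alpha$.

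We next find $t\in\omega^{\omega_1}\cap N$ and $d\in\omega^\omega$, the latter possibly outside $N$, with
\begin{equation}\label{threshold}
g_\delta\circ h\leq_\U d\circ t\quad\text{for every }\delta<\omega_1.
\end{equation}
If $\mathfrak d\leq\lambda$, take in $N$ a dominating family of size $\mathfrak d$. Let $t\in N$ bound $g\circ h$ for all $g$ in this family, and let $d$ be the identity. If $\mathfrak d>\lambda$ we use a standard argument on cofinalities of ultrapowers (cf.\ \cite{BM}). Let $t:=h$. The set $h[B]$ is infinite for every $B\in\U$. Choose an increasing $d$ which is not dominated by any of the functions
$$m\mapsto g_\delta(\min(h[B]\setminus m))\qquad(\delta<\omega_1,\ B\in\U\cap N).$$
For all such $\delta$ and $B$ there is $m\in h[B]$ with $g_\delta(m)<d(m)$. Hence the set $\{\alpha\mid g_\delta(h(\alpha))<d(h(\alpha))\}$ meets every member of a base for $\U$, and \eqref{threshold} follows.

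Let $\beta(\alpha)$ be the least $\beta\in F_\alpha$ with $f(\beta)>d(t(\alpha))$, if there is one. Take two disjoint stationary subsets of $\omega_1$ in $N$. For one of them, say $E$, the set of $\alpha$ for which $\beta(\alpha)$ is defined and lies in $E$ is not in $\U$. Pick $B\in\U\cap N$ disjoint from this set.

By \eqref{threshold}, for each $\delta\in E$ there is $\alpha\in B$ such that $\delta\in F_\alpha$ and $f\leq d(t(\alpha))$ on $F_\alpha\cap\delta$. Fodor's lemma yields a finite set $r$ and an $m<\omega$ such that $f\leq d(m)$ on $r$ and
$$S:=\{\delta\in E\mid\exists\alpha\in B\,(\delta\in F_\alpha\ \wedge\ F_\alpha\cap\delta=r\ \wedge\ t(\alpha)=m)\}$$
is stationary. Neither $f$ nor $d$ occurs in this definition, so $S\in N$. Let $\delta\in S$, as witnessed by $\alpha$. If $f(\delta)>d(m)$ then $\beta(\alpha)=\delta\in E$, contrary to the choice of $B$. Thus $f\leq d(m)$ on $S$.
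\end{proof}

\begin{claim}\label{constant}
Every $f\colon\omega_1\to\omega$ is constant on an uncountable set in $N$.
\end{claim}

\begin{proof}[Proof of claim]
Let $S$ be given by Claim~\ref{bounded} and let $\pi\colon\omega_1\to S$ be a bijection in $N$. The function $f\circ\pi$ has finite range, so it is constant on some $B\in\U\cap N$. Take $\pi[B]$.
\end{proof}

Now let $A\s\omega_1$ be uncountable. It suffices to find an uncountable subset of $A$ in $N$. Let $C$ consist of $0$ and the limit points of $A$ below $\omega_1$, and put $c(\alpha):=\max(C\cap(\alpha+1))$. By Claim~\ref{constant}, $\alpha\mapsto e_\alpha(c(\alpha))$ is constant on an uncountable $S\in N$. Therefore $c\rest S\in N$, and $D:=c[S]$ is an unbounded subset of $C$ which belongs to $N$.

Put $a(\alpha):=\min(A\setminus\alpha)$ and $\alpha':=\min(D\setminus(\alpha+1))$. Then $a(\alpha)<\alpha'$. By Claim~\ref{constant} again, $\alpha\mapsto e_{\alpha'}(a(\alpha))$ is constant on an uncountable $S'\in N$. Hence $a[S']$ belongs to $N$, and it is an uncountable subset of $A$.
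\end{proof}

\section{Bounding the continuum}\label{SecContinuum}

This section is devoted to the following result, in which no ultrafilter is mentioned.

\begin{theorem}\label{continuum}
If $\lambda\geq\max\{\dens,\mathfrak r,\aleph_3\}$ and $\cov(\lambda,\aleph_1)=\lambda$, then $2^{\aleph_0}\leq\lambda$.
\end{theorem}

Fix such a $\lambda$ for the rest of the section.

\subsection{Covering models}
Call a $\lambda$-model $N$ \emph{covering} if every subset of $N$ of size at most $\aleph_1$ is contained in a member of $N$ of size $\aleph_1$.

\begin{lemma}\label{oldsubsets}
Every member of $H(\Theta)$ belongs to a covering model. If $N$ is covering, then every uncountable subset of $N$ has an uncountable subset which belongs to $N$.

In particular, for every sequence $\langle u_i\mid i<\omega_1\rangle$ of members of a covering model $N$ there is an uncountable $J\s\omega_1$ with $\langle u_i\mid i\in J\rangle\in N$.
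\end{lemma}

\begin{proof}
Let $N$ be the union of an $\in$-chain of $\lambda$-models of length $\omega_2$. A subset of $N$ of size at most $\aleph_1$ is contained in some member $N'$ of the chain. Since $N'\in N$ and $\cov(\lambda,\aleph_1)=\lambda$, the model $N$ includes a cofinal subfamily of $[N']^{\aleph_1}$. So $N$ is covering.

If $N$ is covering and $X\s N$ has size $\aleph_1$, let $Z\in N$ be a superset of $X$ of size $\aleph_1$. As $\dens\leq\lambda$, the model $N$ includes a dense family of uncountable subsets of $Z$, and one of them is contained in $X$. For the last assertion take $X:=\{\langle i,u_i\rangle\mid i<\omega_1\}$.
\end{proof}

\begin{lemma}\label{dominating}
$\mathfrak d\leq\lambda$. Consequently, if $\langle u_l\mid l<\omega\rangle$ is a sequence of members of a covering model $N$, then there is a sequence of finite sets $\langle U_l\mid l<\omega\rangle\in N$ with $u_l\in U_l$ for all $l$.
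\end{lemma}

\begin{proof}
Let $N$ be covering and suppose that $\mathfrak d>\lambda$. For $i\leq\omega_1$ choose recursively a $\lambda$-model $M_i$ containing $N$ and $\langle d_j\mid j<i\rangle$, and an increasing $d_i\in\omega^\omega$ not dominated by any member of $M_i$. Put $d:=d_{\omega_1}$.

Let $i<\omega_1$. If $a\in N$ is an infinite subset of $\omega$ then $d$ is not dominated by $m\mapsto d_i(\min(a\setminus m))$, so $d_i(m)\leq d(m)$ for some $m\in a$. Since $N$ includes a reaping family, there is an infinite $a_i\in N$ such that $d_i\leq d$ on $a_i$. By Lemma~\ref{oldsubsets} we have $\langle a_i\mid i\in J\rangle\in N$ for some uncountable $J$. Set
$$d^*(m):=\max\{d_j(m)\mid j\in J,\ m\in a_j\}\leq d(m).$$
Take $i\in J$ so large that these maxima do not change when $J$ is replaced by $J\cap i$. Then $d^*\in M_i$, and $d_i$ is dominated by $m\mapsto d^*(\min(a_i\setminus m))$. This contradicts the choice of $d_i$.

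For the second assertion, cover $\{u_l\mid l<\omega\}$ by a set in $N$ of size $\aleph_1$, and enumerate this set in $N$ in order type $\omega_1$. A countable initial segment contains all the $u_l$. Enumerate this segment in $N$ as $\langle v_m\mid m<\omega\rangle$, and let $g\in N$ dominate a function sending $l$ to an index of $u_l$. Put $U_l:=\{v_m\mid m\leq g(l)\}$.
\end{proof}

\subsection{Continuous reducibility}

\begin{definition}
Let $N$ be a covering model and let $I,I'\in N$ have size at most $\aleph_1$. For $z\in2^I$ and $y\in2^{I'}$ we write $z\leq_Ny$ if $z=\varphi(y)$ for some continuous $\varphi\colon2^{I'}\to2^I$ in $N$. A pair $(y,u)$ is regarded as a function on the disjoint union of the domains. If $I$ is countable, we call $z$ a \emph{real}.
\end{definition}

The relation $\leq_N$ is transitive, and $z\leq_N\emptyset$ means that $z\in N$. Note also that if $z\leq_N(y,u)$ and $u\in N'\supseteq N$, then $z\leq_{N'}y$. The next lemma shows how reductions are glued along unions.

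\begin{lemma}\label{gluing}
Let $N$, $I$, $z$ and $y$ be as above.
\begin{enumerate}
\item Suppose that $\langle b_i\mid i<\omega_1\rangle\in N$ is $\s$-increasing with union $I$, and that $z\rest b_i\leq_Ny$ for all $i$. Then $z\leq_Ny$.
\item Suppose that $\langle I_l\mid l<\omega\rangle\in N$ has union $I$, and that $z\rest I_l\leq_Ny$ for all $l$. Then $z\leq_N(y,z\rest c)$ for some countable $c\s I$ in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varphi_i$ witness $z\rest b_i\leq_Ny$, and take an uncountable $J$ with $\langle\varphi_i\mid i\in J\rangle\in N$. Put $\varphi(y')(v):=\varphi_i(y')(v)$, where $i$ is the least member of $J$ with $v\in b_i$.

(2) By Lemma~\ref{dominating} there is $\langle\Psi_l\mid l<\omega\rangle\in N$ such that $\Psi_l$ is a finite list of continuous maps into $2^{I_l}$, one of which sends $y$ to $z\rest I_l$. Choose a finite $c_l\s I_l$ such that, for $\psi\in\Psi_l$, if $\psi(y)$ agrees with $z$ on $c_l$ then $\psi(y)=z\rest I_l$. By Lemma~\ref{dominating} again we may enlarge these finite sets so that $\langle c_l\mid l<\omega\rangle\in N$. Let $c:=\bigcup_lc_l$.

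Define $\varphi(y',u)(v)$ as follows. Let $l$ be least with $v\in I_l$, and let $\psi$ be the first member of $\Psi_l$ such that $\psi(y')$ agrees with $u$ on $c_l$. Put $\varphi(y',u)(v):=\psi(y')(v)$, or $0$ if there is no such $\psi$. Then $\varphi\in N$ is continuous and $\varphi(y,z\rest c)=z$.
\end{proof}

\subsection{Ranks}
From now on assume, towards a contradiction, that $2^{\aleph_0}>\lambda$. By recursion on $\eta<\omega_4$ choose:
\begin{itemize}
\item a covering model $N_\eta$ containing $\langle(N_{\eta'},\pi_{\eta'},x_{\eta'})\mid\eta'<\eta\rangle$;
\item a bijection $\pi_\eta\colon\lambda\to N_\eta$;
\item a real $x_\eta\in(2^\omega\cap N_\eta)\setminus\bigcup_{\eta'<\eta}N_{\eta'}$.
\end{itemize}
Since $\lambda\geq\aleph_3$, the models increase, and $x_\eta$ exists by elementarity. Note that $\eta\in N_\eta$. The \emph{rank} of a member of $\bigcup_\eta N_\eta$ is the least $\eta$ such that it belongs to $N_\eta$.

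The following lemma uses the idea behind Shelah's construction of partial squares at successors of regular cardinals \cite{Sh}.

\begin{lemma}\label{approach}
Every uncountable $X\s\omega_4$ has a subset $\Xi$ of order type $\omega_1$ such that $\Xi\cap\eta\in N_\eta$ for all $\eta\in\Xi$.
\end{lemma}

\begin{proof}
We may assume that $X$ has order type $\omega_1$ and that $0\notin X$. Let $\zeta:=\sup X$. Fix in $N_0$ a sequence of surjections $s_\eta\colon\omega_3\to\eta$, for $0<\eta<\omega_4$. For each $\eta\in X$ there are club many $\delta<\omega_3$ with $\eta\in s_\zeta[\delta]$ and $s_\zeta[\delta]\cap\eta=s_\eta[\delta]$. Choose one $\delta$ that works for all $\eta\in X$, and put $Z:=s_\zeta[\delta]$. Then $X\s Z$, and $Z\cap\eta\in N_\eta$ for all $\eta\in X$.

The set $\{\mathrm{otp}(Z\cap\eta)\mid\eta\in X\}$ is an uncountable subset of $\omega_3\s N_0$, so it has an uncountable subset $O\in N_0$. Let $\Xi:=\{\eta\in Z\mid\mathrm{otp}(Z\cap\eta)\in O\}$. For $\eta\in\Xi$, the set $\Xi\cap\eta$ is definable from $Z\cap\eta$ and $O$.
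\end{proof}

\begin{lemma}\label{fewranks}
Let $\eta_*<\omega_4$ and let $y\in2^I$, where $I\in N_{\eta_*}$ and $|I|\leq\aleph_1$. At most $\aleph_1$ ordinals above $\eta_*$ are ranks of reals $z\leq_{N_{\eta_*}}y$.
\end{lemma}

\begin{proof}
Write $I$ in $N_{\eta_*}$ as an increasing union of $\omega_1$ countable sets. A continuous map from $2^I$ to a countable power of $2$ depends only on the coordinates in one of them. Hence it suffices to prove that if $I$ is countable then there are only countably many such ranks.

Suppose otherwise. By Lemma~\ref{approach} there are reals $z_i=\varphi_i(y)$, for $i<\omega_1$, with $\varphi_i\in N_{\eta_*}$ continuous, whose ranks $\eta_i>\eta_*$ are strictly increasing and satisfy $\langle\eta_j\mid j<i\rangle\in N_{\eta_i}$. Write $z_i=\pi_{\eta_i}(\tau_i)$ with $\tau_i<\lambda$. Take an uncountable $J$ such that $\langle(\varphi_i,\tau_i)\mid i\in J\rangle\in N_{\eta_*}$. Then $\langle z_j\mid j\in J\cap i\rangle\in N_{\eta_i}$ for every $i$, and so
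$$Y_i:=\{y'\in2^I\mid\forall j\in J\cap i\ \ \varphi_j(y')=z_j\}\in N_{\eta_i}.$$
These sets are closed, contain $y$, and decrease with $i$. As $2^I$ is second countable, the sequence is constant from some $i$ on. Pick $y'\in Y_i\cap N_{\eta_i}$. For $j\in J$ above $i$ we have $y'\in Y_{j+1}$, whence $z_j=\varphi_j(y')\in N_{\eta_i}$. But $z_j$ has rank $\eta_j>\eta_i$.
\end{proof}

\subsection{The array}

\begin{proof}[Proof of Theorem~\ref{continuum}]
For $\xi\in E^{\omega_4}_{\omega_3}$ and $k<\omega$ define $C_{\xi,k}\colon\omega_2\to2$ by
$$C_{\xi,k}(\beta):=x_{\xi+\beta}(k).$$
Note that $C_{\xi,k}\in N_{\xi+\omega_2}$. By Lemma~\ref{fewranks}, at most $\aleph_2$ ordinals are ranks of reals $z$ such that $z\leq_{N_0}C_{\xi,k}\rest\gamma$ for some $k<\omega$ and $\gamma<\omega_2$. Since $\cf(\xi)=\omega_3$, those of them which lie below $\xi$ are bounded below $\xi$. By Fodor's lemma a single $\eta^*<\xi$ is such a bound for stationarily many $\xi$. Put
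$$R:=N_{\eta^*}.$$
Using Lemma~\ref{approach}, choose an increasing sequence $\langle\xi_i\mid i<\omega_1\rangle$ from this stationary set with $\langle\xi_j\mid j<i\rangle\in N_{\xi_i}$ for all $i$. Our array has the real $x_{\xi_i+\beta}$ in column $i<\omega_1$ and row $\beta<\omega_2$.

The first claim says that the columns are independent over $R$. Sums of $2$-valued functions are taken pointwise modulo $2$.

\begin{claim}\label{independent}
Let $S\in N_0$ be a subset of $\omega_2$ of size at most $\aleph_1$, let $k<\omega$ and let $v\s\omega_1$ be finite. If $\sum_{i\in v}C_{\xi_i,k}\rest S\in R$, then $C_{\xi_i,k}\rest S\in R$ for each $i\in v$.
\end{claim}

\begin{proof}[Proof of claim]
By induction on $|v|$ it suffices to treat $i=\max v$. For $j<i$ we have $\xi_j+\omega_2<\xi_i$. So the sum and all the other summands have rank below $\xi_i$, and therefore $C_{\xi_i,k}\rest S$ has rank below $\xi_i$.

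Write $S$ in $N_0$ as an increasing union of countable sets $b_\alpha$, for $\alpha<\omega_1$. The real $C_{\xi_i,k}\rest b_\alpha$ has rank below $\xi_i$, and it is $\leq_{N_0}C_{\xi_i,k}\rest\gamma$ whenever $S\s\gamma<\omega_2$. By the choice of $\eta^*$ it belongs to $R$. Now apply Lemma~\ref{gluing}(1) to $R$ with $y=\emptyset$.
\end{proof}

\begin{claim}\label{rows}
Let $\omega\leq\gamma<\omega_1$ and $k<\omega$. There is $y_{\gamma,k}\in2^\omega$ such that
$$z_\beta:=\langle x_{\xi_i+\beta}(k)\mid i<\gamma\rangle\leq_Ry_{\gamma,k}\quad\text{for all }\beta<\omega_2.$$
\end{claim}

\begin{proof}[Proof of claim]
Otherwise we can choose $\beta_\alpha<\omega_2$ by recursion on $\alpha<\omega_1$ so that
\begin{equation}\label{new}
z_{\beta_\alpha}\not\leq_R\langle z_{\beta_{\alpha'}}\mid\alpha'<\alpha\rangle,
\end{equation}
where the right-hand side is viewed as a member of $2^{\alpha\times\gamma}$. Fix in $N_0$ an injective enumeration $\langle i_n\mid n<\omega\rangle$ of $\gamma$. Since $N_0$ includes a reaping family, for each $\alpha$ there are an infinite $a_\alpha\s\omega$ in $N_0$ and an $\epsilon_\alpha<2$ such that
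$$\sum_{n<m}z_{\beta_\alpha}(i_n)=\epsilon_\alpha\quad\text{for all }m\in a_\alpha.$$
By Lemma~\ref{oldsubsets} we have $\langle(\beta_\alpha,a_\alpha,\epsilon_\alpha)\mid\alpha\in J\rangle\in N_0$ for some uncountable $J$. Put
$$J_m:=\{\alpha\in J\mid m\in a_\alpha\},\qquad S_m:=\{\beta_\alpha\mid\alpha\in J_m\}.$$
The function $\sum_{n<m}C_{\xi_{i_n},k}\rest S_m$ is $\beta_\alpha\mapsto\epsilon_\alpha$, which lies in $N_0$. By Claim~\ref{independent}, $C_{\xi_{i_n},k}\rest S_m\in R$ whenever $n<m$.

Define $z\in2^{J\times\gamma}$ by $z(\alpha,i):=z_{\beta_\alpha}(i)$. We have shown that the restriction of $z$ to $J_m\times\{i_n\}$ belongs to $R$ for all $n<m$. These countably many sets cover $J\times\gamma$, because each $a_\alpha$ is infinite. By Lemma~\ref{gluing}(2), $z\leq_Rz\rest c$ for some countable $c\in R$. Any $\alpha\in J$ with $c\s\alpha\times\gamma$ now violates \eqref{new}.
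\end{proof}

Let $y:=\langle y_{\gamma,k}\mid\omega\leq\gamma<\omega_1,\ k<\omega\rangle$, viewed as a $2$-valued function on a set in $N_0$ of size $\aleph_1$. The real $x_{\xi_i+\beta}$ has rank $\xi_i+\beta$. Hence by Lemma~\ref{fewranks}, for each $i$ at most $\aleph_1$ rows $\beta$ satisfy $x_{\xi_i+\beta}\leq_{N_{\xi_i}}y$. We can therefore fix $\beta<\omega_2$ such that
\begin{equation}\label{free}
x_{\xi_i+\beta}\not\leq_{N_{\xi_i}}y\quad\text{for all }i<\omega_1.
\end{equation}

Define $w\in2^{\omega_1\times\omega}$ by $w(i,k):=x_{\xi_i+\beta}(k)$. By Claim~\ref{rows} and Lemma~\ref{gluing}(1), $w\rest(\omega_1\times\{k\})\leq_Ry$ for every $k$. By Lemma~\ref{gluing}(2) there is $i<\omega_1$ with
$$w\leq_R(y,\,w\rest(i\times\omega)).$$
The function $w\rest(i\times\omega)$ is definable from $\beta$, $\langle\xi_j\mid j<i\rangle$ and $\langle x_\eta\mid\eta<\xi_i\rangle$, so it belongs to $N_{\xi_i}\supseteq R$. Thus $w\leq_{N_{\xi_i}}y$, and in particular $x_{\xi_i+\beta}\leq_{N_{\xi_i}}y$. This contradicts \eqref{free} and completes the proof.
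\end{proof}

A uniform ultrafilter over $\omega_1$ is countably incomplete, so it projects to a nonprincipal ultrafilter over $\omega$. Hence $\mathfrak r\leq\mathfrak u_{\aleph_1}$, and Theorems~\ref{dense} and~\ref{continuum} give:

\begin{corollary}\label{reals}
If $\lambda\geq\max\{\mathfrak u_{\aleph_1},\aleph_3\}$ and $\cov(\lambda,\aleph_1)=\lambda$, then $2^{\aleph_0}\leq\lambda$.
\end{corollary}

\section{Higher powers and Galvin's property}\label{SecHigher}

\subsection{Counting branches}
By a \emph{tree on $\kappa$} we mean a set $T\s2^{<\kappa}$ of size $\kappa$ which is closed under initial segments. Its \emph{branches} are those $x\in2^\kappa$ all of whose proper initial segments lie in $T$. We write $|s|$ for the length of $s$, and $s\wedge t$ for the longest common initial segment of $s$ and $t$. Reducing a bound on $2^\kappa$ to a count of almost disjoint functions, as we do here, is a classical strategy (see \cite{JP}).

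\begin{lemma}\label{branches}
Let $\nu<\kappa$ be infinite regular cardinals and let $\U$ be a $(\nu,\kappa)$-regular ultrafilter. Then every tree $T$ on $\kappa$ has at most $\chi(\U)+\kappa$ branches.
\end{lemma}

\begin{proof}
By regularity we can attach to each point $\alpha$ a set $F_\alpha\in[T]^{<\nu}$ so that each node belongs to $F_\alpha$ for $\U$-many $\alpha$. For $s\in F_\alpha$ let $W(s,\alpha)$ be the set of branches $x$ such that $x$ does not extend $s$, and $|x\wedge s|>|s'\wedge s|$ for every $s'\in F_\alpha$ which does not extend $s$.

For fixed $\alpha$ these sets are pairwise disjoint. Indeed, let $s\neq s'$, where without loss of generality $s'$ does not extend $s$. If $x\in W(s,\alpha)$ then $x\wedge s'=s\wedge s'$. This rules out $x\in W(s',\alpha)$, whether or not $s$ extends $s'$.

Let $E_0,E_1\s E^\kappa_\nu$ be disjoint stationary sets. For a branch $x$ and $\epsilon<2$ put
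$$A^\epsilon_x:=\{\alpha\mid\exists s\in F_\alpha\ (|s|\in E_\epsilon\text{ and }x\in W(s,\alpha))\}.$$
Then $A^0_x\cap A^1_x=\emptyset$, so one of these sets is disjoint from a member of a fixed base of size $\chi(\U)$. If the lemma fails, there are $B\in\U$, $\epsilon<2$ and a set $\mathcal X$ of $\kappa^+$ branches with $A^\epsilon_x\cap B=\emptyset$ for all $x\in\mathcal X$.

As $|T|=\kappa$, there is $x\in\mathcal X$ such that $\{|x\wedge x'|\mid x'\in\mathcal X\setminus\{x\}\}$ is unbounded in $\kappa$. Let $\delta\in E_\epsilon$ be a limit point of this set, and pick $\alpha\in B$ with $x\rest\delta\in F_\alpha$. Since $|F_\alpha|<\cf(\delta)$, some $x'\in\mathcal X$ belongs to $W(x\rest\delta,\alpha)$. Then $\alpha\in A^\epsilon_{x'}\cap B$, a contradiction.
\end{proof}

At successors of regular cardinals the regularity hypothesis can be dropped, by an argument of Benda and Ketonen \cite{BK} which we include for completeness.

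\begin{lemma}\label{successor}
If $\nu$ is regular and $\kappa=\nu^+$, then every tree on $\kappa$ has at most $\mathfrak u_\kappa$ branches.
\end{lemma}

\begin{proof}
Let $\U$ be uniform over $\kappa$. As $\chi(\U)\geq\kappa^+$, we may assume that the tree has at least $\kappa^{++}$ branches. By Lemma~\ref{branches} it suffices to show that $\U$ is then $(\nu,\kappa)$-regular.

The branches give $\kappa^{++}$ functions from $\kappa$ to $\kappa$, any two of which agree only on a bounded set. In a linear order of size $\mu^{++}$ some element has at least $\mu^+$ predecessors. So among these functions there are $g$ and $f_\xi$, for $\xi<\kappa^+$, with $A_\xi:=\{\alpha\mid f_\xi(\alpha)<g(\alpha)\}\in\U$. Composing at each $\alpha$ with an injection of $g(\alpha)$ into $\nu$, we turn $f_\xi\rest A_\xi$ into a function $h_\xi\colon A_\xi\to\nu$. By the same fact on linear orders, after reindexing we have $h_\beta<_\U h_\kappa$ for all $\beta<\kappa$.

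Let $B_\beta$ be the set of $\alpha\in A_\beta\cap A_\kappa$ such that $h_\beta(\alpha)<h_\kappa(\alpha)$, and $f_\beta(\alpha)\neq f_{\beta'}(\alpha)$ for all $\beta'<\beta$. Then $B_\beta\in\U$. For $\alpha\in A_\kappa$, the map $\beta\mapsto h_\beta(\alpha)$ injects $\{\beta<\kappa\mid\alpha\in B_\beta\}$ into the ordinal $h_\kappa(\alpha)<\nu$.
\end{proof}

\begin{lemma}\label{step}
Let $\kappa\leq\lambda$, with $\kappa$ regular. Suppose that $2^{<\kappa}\leq\lambda$, that $\cov(\lambda,\kappa)=\lambda$, and that every tree on $\kappa$ has at most $\lambda$ branches. Then $2^\kappa\leq\lambda$.
\end{lemma}

\begin{proof}
By the first two assumptions there are at most $\lambda$ trees on $\kappa$ such that every $x\in2^\kappa$ is a branch of one of them.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By a theorem of Kunen and Prikry \cite{KP}, if $\nu$ is regular then every uniform ultrafilter over $\nu^+$ projects to a uniform ultrafilter over $\nu$. Hence $\mathfrak u_{\aleph_k}\leq\mathfrak u_{\aleph_n}\leq\lambda$ for $1\leq k\leq n$. Moreover,
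$$\cov(\lambda,\aleph_k)\leq\cov(\lambda,\aleph_n)\cdot\cov(\aleph_n,\aleph_k)=\lambda.$$
Corollary~\ref{reals} gives $2^{\aleph_0}\leq\lambda$. By Lemmas~\ref{successor} and~\ref{step} and induction, $2^{\aleph_k}\leq\lambda$ for all $k\leq n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{kunen}]
Apply Theorem~\ref{main} with $\lambda:=\max\{\mathfrak u_{\aleph_n},\aleph_3\}$. Since $\mathfrak u_{\aleph_n}>\aleph_n$, the inequality $\mathfrak u_{\aleph_n}<2^{\aleph_n}$ implies that $n=1$, $\mathfrak u_{\aleph_1}=\aleph_2$ and $2^{\aleph_1}=\aleph_3$. In that case $2^{\aleph_0}>\aleph_2$, by Lemmas~\ref{successor} and~\ref{step} with $\kappa=\aleph_1$ and $\lambda=\aleph_2$.
\end{proof}

In the language of Galvin's property this reads as follows.

\begin{corollary}
Let $1\leq n<\omega$ and suppose that $\theta:=2^{\aleph_n}<\aleph_\omega$. If $n=1$ assume also that $\theta\neq\aleph_3$. Then $\Gal(\U,\theta,\theta)$ fails for every uniform ultrafilter $\U$ over $\aleph_n$.
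\end{corollary}

\begin{proof}
By Corollary~\ref{kunen}, $\chi(\U)=\theta$. Enumerate $\U$ as $\langle B_\xi\mid\xi<\theta\rangle$ and choose $A_\xi\in\U$ containing no $B_\eta$ with $\eta<\xi$. Each member of $\U$ is contained in fewer than $\theta$ of the sets $A_\xi$.
\end{proof}

For regular ultrafilters the induction continues past $\aleph_\omega$.

\begin{theorem}
Let $\U$ be a regular ultrafilter over an uncountable cardinal $\kappa$. If $\lambda\geq\max\{\chi(\U),\aleph_3\}$ and $\cov(\lambda,\mu)=\lambda$ for all infinite $\mu\leq\kappa$, then $2^\kappa\leq\lambda$.
\end{theorem}

\begin{proof}
The ultrafilter $\U$ is uniform, so $\kappa<\lambda$. Let $\langle B_\beta\mid\beta<\kappa\rangle$ witness regularity. The map $\alpha\mapsto\max\{\beta<\omega_1\mid\alpha\in B_\beta\}$ projects $\U$ to a uniform ultrafilter over $\omega_1$. Thus $2^{\aleph_0}\leq\lambda$ by Corollary~\ref{reals}. We show that $2^\mu\leq\lambda$ by induction on uncountable $\mu\leq\kappa$. For regular $\mu$ use Lemma~\ref{branches}, with $\nu=\omega$, and Lemma~\ref{step}. For singular $\mu$ we have $2^\mu=(2^{<\mu})^{\cf(\mu)}\leq\cov(\lambda,\cf(\mu))\cdot2^{\cf(\mu)}\leq\lambda$.
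\end{proof}

\subsection{What remains of Kunen's problem}
In the absence of large cardinals the covering assumption costs at most one cardinal.

\begin{corollary}\label{nosharp}
Assume that $0^\#$ does not exist, and suppose that $\mathfrak u_{\aleph_n}<2^{\aleph_n}$, where $1\leq n<\omega$. Then $2^{\aleph_n}=(\mathfrak u_{\aleph_n})^+$. Moreover, either $\cf(\mathfrak u_{\aleph_n})\leq\aleph_n$, or else $n=1$ and $\mathfrak u_{\aleph_1}=\aleph_2$.
\end{corollary}

\begin{proof}
By Jensen's covering theorem, $\cov(\lambda,\aleph_n)=\lambda$ whenever $\cf(\lambda)>\aleph_n$. So Theorem~\ref{main} applies to $\lambda=(\mathfrak u_{\aleph_n})^+$. If neither alternative holds, it also applies to $\lambda=\mathfrak u_{\aleph_n}$.
\end{proof}

The assumption $\lambda\geq\aleph_3$ enters only through the array of \S\ref{SecContinuum}. We needed $\aleph_2$ rows to obtain \eqref{free}. To make columns of that size independent we pressed down on $E^{\omega_4}_{\omega_3}$, and this required a chain of $\aleph_4$ models of size $\lambda$. We do not know whether the loss is necessary.

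\begin{question}
Is it consistent that $\mathfrak u_{\aleph_1}=\aleph_2$ and $2^{\aleph_0}=\aleph_3$?
\end{question}

\begin{question}
Is it consistent that $\cov(\mathfrak u_{\aleph_n},\aleph_n)>\mathfrak u_{\aleph_n}$ for some $n\geq1$? In particular, can $\mathfrak u_{\aleph_1}$ be $\aleph_{\omega_1}$?
\end{question}

\end{document}
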